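\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[all,cmtip]{xy}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bS}{\mathbf S}
\newcommand{\Sdot}{\mathbf S_\bullet}
\newcommand{\Dirf}{\mathbf{Dir_f}}
\newcommand{\Gr}{{\textstyle\int}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\cosk}{cosk}
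\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{notn}[equation]{Notation}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title{Localization and comparison in derivator K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide the two conjectures of Maltsiniotis on derivator K-theory that remained after the additivity theorems of Cisinski--Neeman \cite{CN08} and Coley \cite{Col20}. Localization and comparison both fail for derived categories of exact categories, in the lowest possible degree, and they fail for the K-theory of $n$-derivators for every finite $n$. Both hold in the presence of bounded t-structures. In particular, comparison is true for abelian categories. The positive results apply to arbitrary triangulated derivators, because we show that every countable triangulated derivator comes from a stable $\infty$-category.
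\end{abstract}
\keywords{Derivators, algebraic K-theory, localization, theorem of the heart}
\maketitle

\tableofcontents

\section{Introduction}

Quillen's K-theory of an exact category $\cE$ \cite{Qui73} is invariant under exact functors that induce equivalences of bounded derived categories. It is therefore natural to try to construct it from the derived category. Schlichting \cite{Sch02} showed that no functor on triangulated categories can do this while also turning Verdier quotients into long exact sequences. A triangulated derivator remembers much more, namely the derived categories of all finite diagrams in $\cE$, and this is enough to write down Waldhausen's $\Sdot$-construction. The resulting K-theory was introduced by Maltsiniotis \cite{Mal07} and Garkusha \cite{Gar06}. Maltsiniotis made three conjectures about it.
\begin{itemize}
\item \emph{Comparison}: the K-theory of the derivator of $\cE$ agrees with Quillen's K-theory of $\cE$.
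\item \emph{Localization}: an exact sequence of triangulated derivators induces a homotopy fibration, and hence a long exact sequence of K-groups.
\item \emph{Additivity}: the K-theory of the derivator $\D_{\mathrm{cof}}$ of cofiber sequences in $\D$ is $\K(\D)\times\K(\D)$.
\end{itemize}

Additivity was proved by Garkusha \cite{Gar05} for derivators with suitable models, by Cisinski and Neeman \cite{CN08} for all triangulated derivators, and by Coley \cite{Col20} for all left pointed derivators. It amounts to localization for the split exact sequence $\D\to\D_{\mathrm{cof}}\to\D$. Coley asks whether some form of localization holds beyond the split case, and singles out derivators of exact categories.

Less has been known about the other two conjectures. Comparison holds for $K_0$ \cite{Mal07} and $K_1$ \cite{Mur08}. Using work of Neeman, Garkusha \cite{Gar06} showed that Quillen's K-theory of an abelian category is a retract of its derivator K-theory. Muro and Raptis \cite{MR11} proved that the two conjectures cannot both be true, without deciding either one. They also gave differential graded algebras whose Waldhausen and derivator K-groups differ. Raptis \cite{Rap19} extended the theory to $n$-derivators, obtaining a tower of theories $\K^{(n)}$ in which $\K^{(1)}$ is ordinary derivator K-theory. He proved that $\K\to\K^{(n)}$ is $(n+1)$-connected, and expected this bound to be optimal.

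We decide both conjectures, and confirm this expectation for every $n$.\ \\

\noindent\textbf{Main Result.} (Theorems~\ref{thm:heart}, \ref{thm:localization}, \ref{thm:nocomparison} and \ref{thm:nolocalization})
\begin{enumerate}
\item \emph{Localization is false for exact categories.} For every $n\geq1$ there are exact functors $\cE'\to\cE\to\cE''$ of exact categories, inducing an exact sequence of triangulated derivators, such that $K^{(n)}_n(\cE')$ is infinite while $K^{(n)}_{n+1}(\cE'')$ and $K^{(n)}_n(\cE)$ are finite. Thus no choice of boundary maps yields a long exact sequence.
\item \emph{Comparison is false for exact categories.} Let $k$ be a nonzero commutative ring and $R=k[x,y]/(x,y)^2$. The map $K_j(R)\to K^{(n)}_j(R)$ fails to be injective for all $j>n\geq1$.
\item \emph{Localization is true with t-structures.} An exact sequence of triangulated derivators induces a homotopy fibration if each of the three underlying categories admits a bounded t-structure. It induces one after inverting a prime $p$ if every object is killed by a power of $p$.
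\item \emph{Comparison is true for abelian categories.} More generally, if $\D$ is any triangulated derivator and $\D(e)$ has a bounded t-structure with heart $\cA$, then $\K(\cA)\simeq\K(\D)$.
\end{enumerate}

The degrees in (1) and (2) cannot be lowered, since $K_j=K_j^{(n)}$ for $j\leq n$. Part (3) takes additivity for triangulated derivators beyond split sequences, and part (1) shows that such an extension needs some hypothesis. No model is assumed in (3) or (4), and the three t-structures in (3) need not be compatible.

The counterexamples rest on the fact that a self-homotopy of the identity of a complex defines a class in $K_2$, which the derivator necessarily kills. We detect such classes using Waldhausen's computation of the first relative K-group \cite{Wal78}.

The positive results rest on a formula expressing $\K^{(n)}$ through the ordinary K-theory of local systems on wedges of $(n+1)$-spheres. To this we apply the theorem of the heart, due to Neeman \cite{Nee99} and, in the form we need, to Barwick \cite{Bar15}. Muro and Raptis \cite{MR17} compare the two K-theories by a different simplicial construction. The theorem of the heart is applied in a similar way to cochain algebras in \cite{AGH19}.

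To remove the assumption of a model, we prove that every countable triangulated derivator comes from a stable $\infty$-category. The question of which prederivators have models was raised by Arlin \cite{Arl20} and studied in \cite{FKR18}. Our construction follows the pattern of Brown's representability theorem \cite{Bro62}, and ends with an approximation argument in the style of Cisinski \cite{Cis10}.

After some preliminaries, we prove the formula for $\K^{(n)}$ in Section~\ref{sec:ktheory} and construct models in Section~\ref{sec:models}. Section~\ref{sec:positive} contains the positive results. Section~\ref{sec:negative} contains the counterexamples and does not depend on the two sections before it.

\section{Preliminaries}\label{sec:prelim}

We use the conventions of \cite{Gro13} and \cite{Col20}. All derivators take small values and are defined on the 2-category $\Dirf$ of finite direct categories. We take these categories to be built from hereditarily finite sets, so that $\Dirf$ is countable. The final category is $e$, and $\D(e)$ is the \emph{base} of $\D$.

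A derivator is \emph{triangulated} if it is pointed, its cartesian and cocartesian squares coincide, and each underlying diagram functor $\D([1]\times I)\to\Fun([1],\D(I))$ is full and essentially surjective. The categories $\D(I)$ are then triangulated, and restrictions and Kan extensions are exact \cite[\S4]{Gro13}. We call $\D$ \emph{countable} if every $\D(I)$ has countably many objects and morphisms.

\begin{notn}
We write $\colim_A$ for left Kan extension along $\pi_A\colon A\to e$, and we omit restriction functors inside a colimit when they are clear. The Grothendieck construction of $F\colon I\to\Dirf$ is $\Gr F$. It is a finite direct category, opfibered over $I$. For example, $\Gr(U\leftarrow V\to W)$ contains $U$, $V$ and $W$ as full subcategories, with further arrows from $V$ into $U$ and $W$. A category is \emph{strongly contractible} if a zigzag of natural transformations joins its identity functor to a constant functor.
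\end{notn}

We need three standard properties of a triangulated derivator.
\begin{enumerate}
\item[(D1)] Left Kan extension along an opfibration commutes with base change, and in particular is computed by colimits over the fibers \cite[\S1]{Gro13}. Hence a colimit over $\Gr(U\leftarrow V\to W)$ is the pushout of the colimits over $U$, $V$ and $W$.
\item[(D2)] If $u\colon A\to B$ has strongly contractible comma categories $b/u$, then $\colim_Au^\ast Z\to\colim_BZ$ is an isomorphism for all $Z\in\D(B)$. This applies to every right adjoint $u$.
\item[(D3)] A cocartesian square gives rise to a Mayer--Vietoris triangle \cite{GPS14}. Its underlying square is therefore a weak pushout, in which an arrow is invertible if and only if the parallel arrow is.
\end{enumerate}
To see (D2), pass to right adjoints. The claim becomes that $\pi_B^\ast x\to u_\ast u^\ast\pi_B^\ast x$ is invertible, and at $b$ this is the map $x\to\lim_{b/u}\pi^\ast x$. That map is invertible because two functors related by a natural transformation induce the same map on the sets $\Hom(\pi^\ast y,\pi^\ast x)$.

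A small stable $\infty$-category $\cC$ gives a triangulated derivator $\D_\cC\colon I\mapsto h(\cC^I)$. More generally, it gives an $n$-derivator $\D^{(n)}_\cC\colon I\mapsto h_n(\cC^I)$, where $h_n$ denotes the homotopy $n$-category \cite{Rap19}. We write $\hom$ for mapping spectra in $\cC$, and we grade homologically.

By a \emph{cofibration category} we mean a category of cofibrant objects, the dual of the notion in \cite{Bro73}.

\begin{theorem}[Proposition~7.5.6 and Theorem~7.6.17, \cite{Cis19}]\label{thm:cisinski}
The $\infty$-categorical localization $L\cW$ of a cofibration category $\cW$ has finite colimits. The functor $\Ho(\cW^I)\to h((L\cW)^I)$ is an equivalence for every $I\in\Dirf$.
\end{theorem}

In particular, the derivator that \cite{Mal07} attaches to an exact category $\cE$ is equivalent to $\D_\cC$, where $\cC=D^b(\cE)$ is the bounded derived $\infty$-category.

\begin{defn}
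A sequence $\D'\to\D\to\D''$ of cocontinuous morphisms of triangulated derivators is \emph{exact} if, for every $I$, it identifies $\D'(I)$ with a thick subcategory of $\D(I)$ and $\D''(I)$ with the Verdier quotient.
\end{defn}

\begin{lemma}\label{lem:verdier}
If $\cB$ is a thick subcategory of a small stable $\infty$-category $\cC$, then $\D_\cB\to\D_\cC\to\D_{\cC/\cB}$ is exact.
\end{lemma}
\begin{proof}
We must show that $\cC^I/\cB^I\to(\cC/\cB)^I$ is an equivalence. Both sides are generated, as stable categories, by the objects $i_!x$ with $i\in I$ and $x\in\cC$. Indeed, suppose that a diagram $Y$ is supported on a cosieve of $I$ in which $i$ is minimal. Then the cofiber of $i_!Y_i\to Y$ is supported on a smaller cosieve.

It is therefore enough to compare mapping spectra out of $i_!x$. By \cite[Theorem~I.3.3]{NS18}, the mapping spectrum from $i_!x$ to $Y$ in $\cC^I/\cB^I$ is the colimit of $\hom_\cC(x,Y_i/Z_i)$ over $Z\in(\cB^I)_{/Y}$. Evaluation $(\cB^I)_{/Y}\to\cB_{/Y_i}$ has the left adjoint $i_!$, so it is cofinal. The colimit is thus $\hom_{\cC/\cB}(x,Y_i)$, as required.
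\end{proof}

Finally, we recall two theorems on the Waldhausen K-theory of small stable $\infty$-categories.
\begin{enumerate}
\item[(K1)] For $\cB\subset\cC$ thick, $\K(\cB)\to\K(\cC)\to\K(\cC/\cB)$ is a homotopy fibration; see \cite{Wal85} and \cite[Theorem~6.1]{HLS24}.
\item[(K2)] If $\cC$ has a bounded t-structure, the inclusion of the heart induces an equivalence $\K(\cC^\heartsuit)\to\K(\cC)$ \cite[Theorem~6.1]{Bar15}; see also \cite{Efi26}.
\end{enumerate}

\section{Derivator K-theory}\label{sec:ktheory}

For a triangulated derivator $\D$, let $\bS_k\D\subset\D(\Ar[k])$ be the full subcategory of diagrams that vanish on the diagonal and whose rectangles are cocartesian. Let $i\bS_k\D$ be its groupoid of isomorphisms. Then
\begin{equation*}
\K(\D):=\Omega|i\Sdot\D|.
\end{equation*}
A cocontinuous morphism induces a pseudonatural map of simplicial groupoids, and hence a map in the $\infty$-category of spaces. Equivalences of derivators induce equivalences.

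When $\D$ has a model, this construction is a levelwise truncation of Waldhausen's.

\begin{notn}
For $\cC$ a small stable $\infty$-category and $1\leq n\leq\infty$, put
\begin{equation*}
\|\cC\|_n:=\big|[k]\mapsto\tau_{\leq n}(\bS_k\cC)^\simeq\big|,\qquad \K^{(n)}(\cC):=\Omega\|\cC\|_n .
\end{equation*}
We write $\mu\colon\K(\cC)=\K^{(\infty)}(\cC)\to\K^{(n)}(\cC)$ for the map induced by truncation. From now on $n$ is finite. We abbreviate $\K^{(n)}(D^b(\cE))$ to $\K^{(n)}(\cE)$ for an exact category $\cE$, and $\K^{(n)}(\Perf R)$ to $\K^{(n)}(R)$ for a ring $R$.
\end{notn}

The maximal subgroupoid of $h_n(\bS_k\cC)$ is $\tau_{\leq n}(\bS_k\cC)^\simeq$. So $\K^{(n)}(\cC)$ is the K-theory of $\D_\cC^{(n)}$ in the sense of \cite{Rap19}, and $\K^{(1)}(\cC)=\K(\D_\cC)$. Maltsiniotis' comparison map for $\cE$ is the Gillet--Waldhausen equivalence $\K(\cE)\simeq\K(D^b(\cE))$ followed by $\mu$, with $n=1$ \cite[\S1]{MR11}.

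\begin{theorem}[Theorem~5.5, \cite{Rap19}]\label{thm:raptis}
The map $\mu\colon K_j(\cC)\to K^{(n)}_j(\cC)$ is bijective for $j\leq n$ and surjective for $j=n+1$.
\end{theorem}

Truncation is awkward to combine with theorems about K-theory. Our first aim is to replace it by an operation on $\cC$. Consider the cosimplicial space
\begin{equation*}
A^m:=|\sk_{n+1}\Delta^m|.
\end{equation*}
Each $A^m$ is a wedge of $(n+1)$-spheres, possibly of none, and $A^0$ is a point. We write $\cC^{A^m}$ for the stable $\infty$-category of functors from the $\infty$-groupoid $A^m$ to $\cC$.

\begin{theorem}\label{thm:spheres}
There is a natural equivalence
\begin{equation*}
\K^{(n)}(\cC)\simeq\big|[m]\mapsto\K(\cC^{A^m})\big|
\end{equation*}
under which $\mu$ is the inclusion of the term $m=0$.
\end{theorem}
\begin{proof}
We first claim that, for any Kan complex $Y$, the natural map
\begin{equation*}
Y\longrightarrow|\Map(A^\bullet,Y)|
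\end{equation*}
is an $n$-truncation. The target is the realization of the bisimplicial set
\begin{equation*}
(m,l)\longmapsto\Hom(\sk_{n+1}\Delta^m\times\Delta^l,Y)=\cosk_{n+1}(Y^{\Delta^l})_m .
\end{equation*}
The map from $Y$ is modelled by the restriction map out of $\Hom(\Delta^m\times\Delta^l,Y)$. For fixed $l$, this is the map $Y^{\Delta^l}\to\cosk_{n+1}(Y^{\Delta^l})$, the usual model for the $n$-truncation of a Kan complex. All structure maps in the $l$-direction are therefore equivalences, on both the source and the target. This proves the claim.

Colimits in functor categories are computed pointwise, so
\begin{equation*}
\Map\big(A^m,(\bS_k\cC)^\simeq\big)\simeq\big(\bS_k(\cC^{A^m})\big)^\simeq
\end{equation*}
naturally in $k$ and $m$. Realizing first in $m$ gives $\|\cC\|_n$, by the claim. Realizing first in $k$ gives $\big|\|\cC^{A^\bullet}\|_\infty\big|$. The spaces $\|\cC^{A^m}\|_\infty$ are pointed and connected, so $\Omega$ commutes with the remaining realization.
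\end{proof}

\begin{cor}\label{cor:heart}
If $\cC$ admits a bounded t-structure, then $\mu\colon\K(\cC)\to\K^{(n)}(\cC)$ is an equivalence for every $n\geq1$.
\end{cor}
\begin{proof}
Give $\cC^{A^m}$ the pointwise t-structure, which is bounded because $A^m$ is connected. Its heart is $\Fun(A^m,\cC^\heartsuit)$. Since $A^m$ is simply connected and $\cC^\heartsuit$ is an ordinary category, the constant diagram functor $\cC\to\cC^{A^m}$ is an equivalence on hearts. By (K2) it is an equivalence on K-theory. The simplicial space in Theorem~\ref{thm:spheres} is therefore constant.
\end{proof}

There is a second, more elementary, situation in which truncation does no harm.

\begin{prop}\label{prop:awayfromp}
If every object of $\cC$ is killed by a power of the prime $p$, then $\mu\colon K_\ast(\cC)[1/p]\to K^{(n)}_\ast(\cC)[1/p]$ is an isomorphism.
\end{prop}
\begin{proof}
The mapping spectra of $\bS_k\cC$ are finite limits of those of $\cC$, so their homotopy groups are $p$-power torsion. Thus the fibers of $(\bS_k\cC)^\simeq\to\tau_{\leq n}(\bS_k\cC)^\simeq$ are simply connected with $p$-power torsion homotopy groups. These maps are therefore isomorphisms on homology with coefficients in $\Z[1/p]$, and so is their realization $\|\cC\|_\infty\to\|\cC\|_n$. Both spaces are connected H-spaces under direct sum, and the result follows.
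\end{proof}

We end this section with the classes that will obstruct comparison in general.

\begin{defn}
Let $X\in\cC$ and $h\in\pi_m\hom(X,X)$ with $m\geq1$. Regard $h$ as an element of $\pi_m(\operatorname{Aut}(X),\id)=\pi_{m+1}(\cC^\simeq,X)$. The \emph{symbol}
\begin{equation*}
\sigma(X,h)\in K_{m+1}(\cC)
\end{equation*}
is its image under the canonical map $\cC^\simeq\to\K(\cC)$, translated to the base point.
\end{defn}

Symbols are additive in $h$ and natural in exact functors. Since $\cC^\simeq\to\K(\cC)$ is a map of H-spaces, we also have $\sigma(X\oplus X',h\oplus0)=\sigma(X,h)$.

\begin{lemma}\label{lem:symbol}
If $m\geq n$, then $\mu\,\sigma(X,h)=0$ in $K^{(n)}_{m+1}(\cC)$.
\end{lemma}
\begin{proof}
The map $\cC^\simeq\to\K(\cC)$ is adjoint to the inclusion of the $1$-skeleton in the $\Sdot$-direction. Its composite with $\mu$ therefore factors through $\tau_{\leq n}\cC^\simeq$, whose $\pi_{m+1}$ vanishes.
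\end{proof}

\section{Models}\label{sec:models}

The arguments of the previous section need an $\infty$-category, and an abstract derivator does not come with one. In the countable case we can build one.

\begin{theorem}\label{thm:model}
Every countable triangulated derivator $\D$ is equivalent to $\D_\cC$ for a small stable $\infty$-category $\cC$.
\end{theorem}

The plan is to assemble one large coherent diagram in $\D$, so generic that all of $\D$ can be read off from the colimits of its finite parts.

Fix $J\in\Dirf$ and $X\in\D(J)$. Let $\cW_J$ be the ordinary category of finite direct categories over $J$, with strictly commuting triangles as morphisms. A functor $F\colon I\to\cW_J$ gives functors $p\colon\Gr F\to I$ and $q\colon\Gr F\to J$, and we set
\begin{equation*}
\Phi(F;X):=p_!q^\ast X\in\D(I).
\end{equation*}
By (D1), its value at $i$ is $\colim_{F(i)}X$. A map $F\to F'$ induces a functor $t\colon\Gr F\to\Gr F'$ over $I\times J$, and the counit of $t_!\dashv t^\ast$ gives a map $\Phi(F;X)\to\Phi(F';X)$.

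For $u\colon I'\to I$, property (D1) gives isomorphisms $\Phi(Fu;X)\cong u^\ast\Phi(F;X)$. These are mates, so they respect composition in $u$. They also respect a natural transformation $\alpha\colon u\Rightarrow v$. Indeed, the cocartesian lifts of $\alpha$ form a natural transformation between the two resulting functors $\Gr Fu\to\Gr F$. It lies over $\alpha$ and is sent by $q$ to an identity, so functoriality of mates applies again. Thus $\Phi(-;X)$ is a morphism of prederivators $\Fun(-,\cW_J)\to\D$.

An \emph{extension} of $(J,X)$ is a pair $(J',X')$ with a full inclusion $J\subset J'$ and an isomorphism $X'|_J\cong X$. It identifies $\Phi(F;X')$ with $\Phi(F;X)$ for every $F\colon I\to\cW_J$.

\begin{lemma}\label{lem:extension}
Let $F\colon I\to\cW_J$, and let $f\colon\Phi(F;X)\to Y$ be a map in $\D(I)$. There are an extension $(J',X')$ and a map $\theta\colon F\to F'$ in $\cW_{J'}^I$ such that $\Phi(\theta;X')$ is isomorphic to $f$ under $\Phi(F;X)$.
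\end{lemma}
\begin{proof}
Write $P=\Gr F$, and put
\begin{equation*}
J'=\Gr\big(J\xleftarrow{q}P\xrightarrow{p}I\big),\qquad F'(i)=\Gr\big(F(i)\xleftarrow{\lambda}p/i\longrightarrow I/i\big).
\end{equation*}
Here $\lambda$ sends $(i',a,g\colon i'\to i)$ to $F(g)(a)$, and is left adjoint to the inclusion $F(i)\subset p/i$. The second span maps to the first, naturally in $i$, so $F'$ is a functor $I\to\cW_{J'}$. Let $\theta\colon F\to F'$ be the inclusion.

Let $c\colon I\to J'$ be the inclusion, which is a cosieve. Let $s\colon M\to J'$ be the complementary sieve, and let $r\colon M\to J$ be the retraction given by $q$ on $P$. Applying $\Phi(-;Z)$ to the diagram $i\mapsto I/i$ gives $c^\ast Z$. We therefore have maps
\begin{equation*}
\Phi(F;Z)\xrightarrow{\ \theta_Z\ }\Phi(F';Z)\xleftarrow{\ \kappa_Z\ }c^\ast Z,
\end{equation*}
natural in $Z\in\D(J')$. By (D1), at $i$ they are the two maps into the pushout of
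\begin{equation}\label{eq:span}
\colim_{F(i)}Z\longleftarrow\colim_{p/i}Z\longrightarrow Z_{c(i)}.
\end{equation}
If $s^\ast Z$ is in the essential image of $r^\ast$, then the left arrow in \eqref{eq:span} is invertible, by (D2) for the right adjoint $F(i)\subset p/i$. In that case $\kappa_Z$ is invertible.

Now take $X_0=s_!r^\ast X$. Then $s^\ast X_0\cong r^\ast X$, so $\kappa_{X_0}$ is invertible. Since $s/c(i)=p/i$, the pointwise formula for $s_!$ shows that the right arrow in \eqref{eq:span} is invertible for $Z=X_0$. So $\theta_{X_0}$ is invertible too. We use these two isomorphisms to identify $\Phi(F;X)$ with $c^\ast X_0$.

Choose a distinguished triangle $V\to c^\ast X_0\xrightarrow{f}Y\to\Sigma V$, and let $X'$ be a cone of the adjoint map $c_!V\to X_0$. Because $c$ is a cosieve, $s^\ast c_!V=0$ and $c^\ast c_!V\cong V$. Hence $X_0\to X'$ is invertible on $M$. It follows that $(J',X')$ is an extension and that $\kappa_{X'}$ is invertible. Moreover, $c^\ast X_0\to c^\ast X'$ is isomorphic to $f$ under $c^\ast X_0$. The commutative diagram
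\begin{equation*}
\xymatrix{
\Phi(F;X_0)\ar[r]^-\cong\ar[d]_-\cong&\Phi(F';X_0)\ar[d]&c^\ast X_0\ar[l]_-\cong\ar[d]\\
\Phi(F;X')\ar[r]_-{\theta_{X'}}&\Phi(F';X')&c^\ast X'\ar[l]^-\cong
}
\end{equation*}
completes the proof.
\end{proof}

Next we give $\cW_J$ a homotopy theory. Call a map $A\to B$ a \emph{weak equivalence} if $\colim_AX\to\colim_BX$ is invertible. Call it a \emph{cofibration} if it is a Dwyer map \cite{Tho80}. This means that it identifies $A$ with a sieve in $B$, and that each slice $A/b$ either is empty or has a final object, whose source we denote by $\rho(b)$.

Dwyer maps are closed under composition and under pushout. The pushout $B'$ of $A\subset B$ along $f\colon A\to A'$ has an explicit description \cite[\S2]{HORR22}. It contains $A'$ as a sieve, with complement $B\setminus A$. For $a'\in A'$ and $b\in B\setminus A$ we have
\begin{equation}\label{eq:dwyer}
\Hom_{B'}(a',b)=\Hom_{A'}(a',f\rho(b))
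\end{equation}
if $A/b$ is nonempty, and this set is empty otherwise. In particular, $B'$ is finite direct.

\begin{lemma}\label{lem:cofcat}
These classes make $\cW_J$ a cofibration category with functorial factorizations. The morphism $\Phi(-;X)$ sends pushouts along cofibrations to cocartesian squares.
\end{lemma}
\begin{proof}
We begin with the second claim. In the notation above, consider the functor $u\colon\Gr(A'\leftarrow A\to B)\to B'$. By (D1) and (D2), it suffices to show that each $z/u$ is strongly contractible. If $z\in B\setminus A$, then $z/u=z/B$ has an initial object. If $z\in A'$, then
\begin{equation*}
z/u=\Gr\big(z/A'\leftarrow z/A\to z/B\big),
\end{equation*}
where the comma categories are formed in $B'$. By \eqref{eq:dwyer}, the inclusion $z/A\to z/B$ has a right adjoint. Hence so does the inclusion of $\Gr(z/A'\leftarrow z/A)$ in $z/u$. The inclusion of $z/A'$ in $\Gr(z/A'\leftarrow z/A)$ has a left adjoint, and $z/A'$ has an initial object. This proves the second claim. By (D3), it follows that acyclic cofibrations are stable under pushout.

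Weak equivalences satisfy two-out-of-three, isomorphisms are acyclic cofibrations, and every $\varnothing\to A$ is a cofibration. It remains to factor a map $f\colon A\to B$. Let $\Xi=(0\to1\leftarrow2)$, and view $A\times\Xi$ over $J$ through its projection to $A$. This projection is a weak equivalence by (D2), so the Dwyer map $A\times\{2\}\to A\times\Xi$ is an acyclic cofibration. Let $M_f$ be its pushout along $f$. Then $B\to M_f$ is a weak equivalence, and so is its retraction $M_f\to B$. The inclusion $A\times\{0\}\to M_f$ is a Dwyer map, and its composite with this retraction is $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Since $\D$ and $\Dirf$ are countable, a pair $(J,X)$ poses only countably many problems $(I,F,f)$ of the kind solved in Lemma~\ref{lem:extension}. Both problems and solutions persist under extension. Starting from $J_0=\varnothing$ and enumerating diagonally, we obtain a chain of extensions $(J_m,X_m)$ in which every problem that arises is eventually solved.

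Let $\cW=\bigcup_m\cW_{J_m}$. This is a cofibration category. So is each $\cW^I$, with the pointwise structure, because factorizations are functorial. Every finite diagram in $\cW$ lies in some $\cW_{J_m}$, so we obtain a morphism $\Phi\colon\Fun(-,\cW)\to\D$. For each $I$ it has the following properties.
\begin{enumerate}
\item[(a)] A map in $\cW^I$ is a weak equivalence if and only if $\Phi$ inverts it.
\item[(b)] $\Phi$ preserves finite coproducts, and it sends pushouts along cofibrations to weak pushouts in $\D(I)$.
\item[(c)] Every map $\Phi F\to Y$ in $\D(I)$ is isomorphic under $\Phi F$ to the image of some map $F\to F'$.
\end{enumerate}
Here (a) holds because isomorphisms in $\D(I)$ are detected pointwise. The same is true of cocartesian squares, so (b) follows from Lemma~\ref{lem:cofcat} and (D3). Property (c) holds by construction.

We claim that the induced functor $\Ho(\cW^I)\to\D(I)$ is an equivalence. It is essentially surjective by (c), applied with $F=\varnothing$.

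For fullness, let $f\colon\Phi F\to\Phi G$. By (c), the map $(f,\id)\colon\Phi(F\sqcup G)\to\Phi G$ is realized by some $F\sqcup G\to H$. Then $G\to H$ is a weak equivalence by (a), and $f$ is the image of the zigzag $F\to H\leftarrow G$.

For faithfulness, the calculus of fractions \cite{Bro73} lets us put two parallel morphisms over a common denominator. So consider maps $f,g\colon F\to G$ in $\cW^I$ with $\Phi f=\Phi g$. Choose a cylinder $F\sqcup F\to\Cyl F\to F$, and let $j\colon G\to H$ be the pushout of $F\sqcup F\to\Cyl F$ along $(f,g)$. Then $jf=jg$ in $\Ho(\cW^I)$. The identity of $\Phi G$ and the composite $\Phi\Cyl F\to\Phi F\xrightarrow{\Phi f}\Phi G$ agree on $\Phi(F\sqcup F)$. By (b), the map $\Phi j$ therefore has a retraction. By (c), this retraction is realized by some $H\to H'$, and $G\to H'$ is a weak equivalence by (a). Thus $j$ is a split monomorphism in $\Ho(\cW^I)$, and $f=g$ there. This proves the claim.

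Put $\cC=L\cW$. By Theorem~\ref{thm:cisinski}, it has finite colimits, and the prederivator $I\mapsto h(\cC^I)$ is equivalent to $\D$. It remains to show that $\cC$ is stable. Its initial object $\varnothing$ is final in $h\cC$. For every finite complex $T$, the set $[T,\Map(x,\varnothing)]=\pi_0\Map(T\otimes x,\varnothing)$ is therefore a point, and so $\cC$ is pointed. Suspension is an equivalence on $h\cC$. Since $\pi_k\Map(x,y)=\pi_0\Map(\Sigma^kx,y)$ and every object is a suspension, it is an equivalence on $\cC$. Hence $\cC$ is stable \cite[Corollary~1.4.2.27]{Lur17}.
\end{proof}

For the purposes of K-theory, countability is no restriction. In the next lemma, subderivators are not required to be full.

\begin{lemma}\label{lem:countable}
Every triangulated derivator $\D$ is a directed union of countable triangulated subderivators $\D_\alpha$, with $i\Sdot\D=\bigcup_\alpha i\Sdot\D_\alpha$. Every exact sequence is a directed union of exact sequences of such subderivators. If some of the bases carry bounded t-structures, we may arrange that these restrict to bounded t-structures on the subderivators.
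\end{lemma}
\begin{proof}
Regard $\D$ as a many-sorted first-order structure, whose sorts are the objects and the morphisms of each $\D(I)$. The language has symbols for the category structures, for the functors $u^\ast$ and transformations $\alpha^\ast$, and for chosen adjoints $u_!$ and $u_\ast$ with their units and counits. For an exact sequence, take all three derivators, and add symbols for the two morphisms and their structure isomorphisms. For a t-structure, add predicates for its two halves. This language is countable.

The axioms of a triangulated derivator are first-order. So are the notions of zero object, cocartesian square and distinguished triangle, the cocontinuity of a morphism, and the axioms of a t-structure. Exactness of a sequence is first-order as well. It says that the first functor is an equivalence onto the kernel of the second, and that the second is essentially surjective and computes morphisms by the Verdier calculus of fractions.

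By the downward L\"owenheim--Skolem theorem, the countable elementary substructures form a directed family whose union is the whole structure. They inherit all the properties above, and their inclusions preserve and reflect isomorphisms, zero objects and cocartesian squares. Boundedness is inherited too, because for fixed $a$ and $b$ it is a first-order property of an object to lie in degrees $[a,b]$.
\end{proof}

\section{Localization and the theorem of the heart}\label{sec:positive}

Let $\D$ be a triangulated derivator whose base has a bounded t-structure with heart $\cA$. Let $\bS_k\D^\heartsuit\subset\bS_k\D$ be the full subcategory of diagrams whose values all lie in $\cA$. A distinguished triangle with terms in $\cA$ is a short exact sequence, so taking underlying diagrams defines a simplicial functor $\Sdot\D^\heartsuit\to\Sdot\cA$.

\begin{theorem}\label{thm:heart}
Both maps in
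\begin{equation*}
\K(\cA)\longleftarrow\Omega|i\Sdot\D^\heartsuit|\longrightarrow\K(\D)
\end{equation*}
are equivalences. Moreover, Maltsiniotis' comparison map is an equivalence for every small abelian category.
\end{theorem}
\begin{proof}
All three spaces commute with the directed union of Lemma~\ref{lem:countable}, so we may assume that $\D$ is countable. By Theorem~\ref{thm:model} we may then assume that $\D=\D_\cC$. The t-structure on $h\cC$ is by definition a t-structure on $\cC$.

The heart $\cC^\heartsuit=\cA$ is an ordinary category, so $\bS_k\D^\heartsuit\to\bS_k\cA$ is an equivalence for each $k$. The resulting map $\K(\cA)\to\K(\D)$ is the composite
\begin{equation*}
\K(\cA)\longrightarrow\K(\cC)\xrightarrow{\ \mu\ }\K^{(1)}(\cC).
\end{equation*}
This is an equivalence by (K2) and Corollary~\ref{cor:heart}. The last assertion is Corollary~\ref{cor:heart} for $\cC=D^b(\cA)$.
\end{proof}

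Now let $\D'\to\D\to\D''$ be an exact sequence. The composite takes values in zero objects, and the $\Sdot$-construction on zero objects is contractible. We thus have a canonical map from $\K(\D')$ to the homotopy fiber of $\K(\D)\to\K(\D'')$.

\begin{theorem}\label{thm:localization}
Let $\D'\to\D\to\D''$ be an exact sequence of triangulated derivators.
\begin{enumerate}
\item If each of $\D'(e)$, $\D(e)$ and $\D''(e)$ admits a bounded t-structure, then $\K(\D')\to\K(\D)\to\K(\D'')$ is a homotopy fibration.
\item If every object of $\D(e)$ is killed by a power of the prime $p$, then the map from $\K(\D')$ to the homotopy fiber is an isomorphism on $\pi_\ast[1/p]$.
\end{enumerate}
\end{theorem}
\begin{proof}
Homotopy fibers and homotopy groups commute with filtered colimits. By Lemma~\ref{lem:countable} we may therefore assume that all three derivators are countable. Choose $\cC$ with $\D_\cC\simeq\D$, and let $\cB\subset\cC$ be the thick subcategory corresponding to $\D'(e)$.

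An object of $\D(I)$ vanishes in $\D''(I)$ if and only if it does so pointwise. Hence $\D'\simeq\D_\cB$. By Lemma~\ref{lem:verdier}, both $\D''(I)$ and $\D_{\cC/\cB}(I)$ are localizations of $\D(I)$ at the same class of maps. The universal property of localization, which applies to functors and to natural transformations, then identifies our sequence with $\D_\cB\to\D_\cC\to\D_{\cC/\cB}$.

The maps $\mu$ compare the homotopy fibration (K1) with the sequence in question. In case (1), all three are equivalences by Corollary~\ref{cor:heart}. In case (2), the hypothesis passes to $\cB$ and $\cC/\cB$, and we apply Proposition~\ref{prop:awayfromp} and the five lemma.
\end{proof}

The last paragraph of the proof applies equally to $\K^{(n)}$, for any sequence $\cB\to\cC\to\cC/\cB$ satisfying one of the two hypotheses.

\begin{ex}
Let $U$ be an open subscheme of a regular noetherian scheme $X$, with complement $Z$. Part (1) applies to $\Perf_Z(X)\to\Perf(X)\to\Perf(U)$, a sequence that is rarely split. By Theorem~\ref{thm:heart}, Quillen's localization and d\'evissage theorems for abelian categories \cite{Qui73} also hold in derivator K-theory.
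\end{ex}

\section{Counterexamples}\label{sec:negative}

By Lemma~\ref{lem:symbol}, comparison fails as soon as we find a nonzero symbol. Symbols are easy to detect over a connective differential graded algebra with higher homotopy. We therefore begin with an ordinary ring whose perfect complexes split off those of such an algebra.

\begin{notn}
Let $k$ be a commutative ring and $m\geq1$. Let $N=N_m(k)$ be the $k$-algebra with basis $e_i,a_i$ for $i\in\Z/(m+1)$ and the following multiplication. The $e_i$ are orthogonal idempotents with sum $1$, we have $a_i=e_{i-1}a_ie_i$, and all products $a_ia_j$ vanish. This is the algebra of a cyclic quiver modulo paths of length two.

Write $P_i=e_iN$ for the right module at the vertex $i$, so that $a_i$ is a map $P_i\to P_{i-1}$. Let $X$ be the complex
\begin{equation*}
P_m\xrightarrow{a_m}P_{m-1}\longrightarrow\cdots\longrightarrow P_1\xrightarrow{a_1}P_0,
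\end{equation*}
with $P_i$ in degree $i$. The map $a_0\colon P_0\to P_m$ is the only component of a chain endomorphism $h$ of $X$ of degree $m$.
\end{notn}

\begin{prop}\label{prop:cyclic}
There are isomorphisms, natural in $k$,
\begin{equation*}
K_m(N)\cong K_m(k)^{m+1},\qquad K_{m+1}(N)\cong K_{m+1}(k)^{m+1}\oplus k .
\end{equation*}
The summand $k$ is embedded by $c\mapsto\sigma(X,ch)$.
\end{prop}
\begin{proof}
The module $\Hom(P_j,P_i)$ is free on the identity if $i=j$, free on $a_j$ if $i=j-1$, and zero otherwise. For $1\leq j\leq m$, the complex $\hom(P_j,X)$ therefore consists of two copies of $k$ joined by an isomorphism, and is acyclic. The complex $\hom(P_0,X)$ is $k\oplus k[m]$, with generators $\id$ and $a_0$ and zero differential.

Let $\cB\subset\Perf(N)$ be the thick subcategory generated by $P_1,\dots,P_m$. We have just seen that $\hom(\cB,X)=0$. The cofiber of the inclusion $P_0\to X$ lies in $\cB$. Hence $\cB$ and $X$ generate $\Perf(N)$, and the differential graded algebra $E=\End(X)$ is quasi-isomorphic to $\hom(P_0,X)$ as a complex. Its only nonzero homotopy groups are
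\begin{equation*}
\pi_0E=k\cdot\id,\qquad\pi_mE=k\cdot h .
\end{equation*}
Also $\hom(P_i,P_j)=0$ for $1\leq i<j\leq m$. So $\Perf(N)$ has a semiorthogonal decomposition into $\Perf(E)$, generated by $X$, and $m$ copies of $\Perf(k)$. Waldhausen's additivity theorem gives $\K(N)\simeq\K(E)\times\K(k)^m$.

The unit $k\to E$ splits the map $E\to\pi_0E=k$, so $\K(k)$ is a factor of $\K(E)$. The complementary factor is $m$-connected, with $\pi_{m+1}\cong\pi_mE$ \cite[Propositions~1.1 and~1.2]{Wal78}.

We recall the argument, in order to identify the generators. The fiber of $B\mathrm{GL}(E)\to B\mathrm{GL}(k)$ is $m$-connected, and its $\pi_{m+1}$ is the group $M_\infty(\pi_mE)$ of finite matrices. The first relative homology group of this map is therefore
\begin{equation*}
H_0\big(\mathrm{GL}(k);M_\infty(\pi_mE)\big)\cong\pi_mE,
\end{equation*}
where the isomorphism is the trace. The plus construction preserves homology and produces a map of H-spaces. By the relative Hurewicz theorem, this group is then the first relative K-group. An element $ch\in\pi_mE$ is the trace of a $1\times1$ matrix, so it comes from $\pi_{m+1}B\mathrm{GL}_1(E)$. Its image in K-theory is by definition $\sigma(X,ch)$.
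\end{proof}

Already $N_1(k)$, of rank four over $k$, contradicts the comparison conjecture in degree two. By folding up the cyclic quivers, we can treat all degrees with a single commutative ring.

Let $R=R(k)=k[x,y]/(x,y)^2$. Let $Y$ be the complex $R\xrightarrow{y}\cdots\xrightarrow{y}R$ in degrees $m,\dots,0$. Let $g$ be its chain endomorphism of degree $m$ given by $x\colon Y_0\to Y_m$. Since all products $a_ia_j$ vanish, there is a homomorphism of $k$-algebras
\begin{equation*}
\varphi\colon R\longrightarrow N,\qquad x\mapsto a_0,\qquad y\mapsto a_1+\dots+a_m .
\end{equation*}

\begin{lemma}\label{lem:fold}
For every $c\in k$ we have $\varphi_\ast\sigma(Y,cg)=\sigma(X,ch)$.
\end{lemma}
\begin{proof}
In each degree, $Y\otimes_RN$ is $\bigoplus_jP_j$. Its differential is $a_j\colon P_j\to P_{j-1}$ for $j\neq0$, and is zero on $P_0$. So it splits as a sum of complexes $X^{(r)}$ for $r\in\Z/(m+1)$, where $X^{(r)}_i=P_{i+r}$. We have $X^{(0)}=X$.

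The only nonzero component of $g\otimes N$ is $a_0$, from $P_0$ in degree $0$ to $P_m$ in degree $m$. Both of these summands belong to $X^{(0)}$. Thus $g\otimes N=h\oplus0$.
\end{proof}

\begin{theorem}\label{thm:nocomparison}
Let $k$ be a commutative ring and $R=k[x,y]/(x,y)^2$. For all $j>n\geq1$, the kernel of $\mu\colon K_j(R)\to K^{(n)}_j(R)$ contains a copy of the additive group of $k$. In particular, if $k\neq0$, then the comparison conjecture fails for the exact category of finitely generated projective $R$-modules, and the bound of Theorem~\ref{thm:raptis} is optimal for every $n$.
\end{theorem}
\begin{proof}
Take $m=j-1$. The homomorphism $k\to K_j(R)$ given by $c\mapsto\sigma(Y,cg)$ is injective, by Lemma~\ref{lem:fold} and Proposition~\ref{prop:cyclic}. Its image is killed by $\mu$, by Lemma~\ref{lem:symbol}.
\end{proof}

To contradict localization, we want a symbol in a quotient category that does not lift. Its boundary is then a nonzero class one degree lower, where $\mu$ is still injective. We obtain such symbols by inverting a variable.

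From now on, let $k=\F_p[t]$ and $k'=\F_p[t^{\pm1}]$. Let $\Lambda$ be either $N_n(k)$ or $R(k)$. Consider the following exact categories of right modules.
\begin{itemize}
\item $\cE''$ consists of the finitely generated projective $\Lambda[t\inv]$-modules.
\item $\cE$ consists of the $\Lambda$-modules $M$ that have a resolution of length at most one by finitely generated projectives and for which $M[t\inv]$ is projective.
\item $\cE'\subset\cE$ consists of those $M$ with $M[t\inv]=0$.
\end{itemize}
Inclusion and localization give exact functors $\cE'\to\cE\to\cE''$. The next lemma is the derived form of the classical localization theorem for a central nonzerodivisor. We include a proof because we need exactness without idempotent completion.

\begin{lemma}\label{lem:sequence}
The sequence $D^b(\cE')\to D^b(\cE)\to D^b(\cE'')$ is equivalent to
\begin{equation*}
\cT\longrightarrow\Perf(\Lambda)\longrightarrow\Perf(\Lambda[t\inv]),
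\end{equation*}
where $\cT$ is the kernel of the second functor. It induces an exact sequence of triangulated derivators.
\end{lemma}
\begin{proof}
Every object of $\cE$ has a finite projective resolution, so $D^b(\cE)\simeq\Perf(\Lambda)$. Modulo a nilpotent ideal, $\Lambda[t\inv]$ is a product of copies of the principal ideal domain $k'$. Hence every object of $\cE''$ is the localization of a finitely generated projective $\Lambda$-module. Inverting the central element $t$ simply localizes the morphism groups between perfect complexes. It follows that $\Perf(\Lambda)/\cT\simeq\Perf(\Lambda[t\inv])$.

For the first term we use Keller's criterion \cite[Theorem~12.1]{Kel96}. It says that $D^b(\cE')\to D^b(\cE)$ is fully faithful if every conflation $H\to M\to M''$ in $\cE$ with $H\in\cE'$ maps, by the identity on $H$, to a conflation in $\cE'$.

Given such a conflation, choose a finitely generated projective $L$ and a map $L\to M$ that becomes invertible after inverting $t$. Since $L$ has no $t$-torsion, it injects into both $M$ and $M''$. The quotients are $t$-torsion, and mapping cones give them projective resolutions of length one. So $H\to M/L\to M''/L$ is the required conflation.

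The category $\cE'$ is idempotent complete, and hence so is $D^b(\cE')$ \cite{BS01}. Its image is therefore a thick subcategory of $\cT$, and it contains $\Lambda/t$. Every $T\in\cT$ is a retract of the cofiber of some $t^r\colon T\to T$, and this cofiber lies in the thick subcategory generated by $\Lambda/t$. Thus the image is all of $\cT$. The last assertion follows from Lemma~\ref{lem:verdier}.
\end{proof}

\begin{theorem}\label{thm:nolocalization}
Let $p$ be a prime and $n\geq1$.
\begin{enumerate}
\item For $\Lambda=N_n(\F_p[t])$, the group $K^{(n)}_n(\cE')$ is infinite, while $K^{(n)}_{n+1}(\cE'')$ and $K^{(n)}_n(\cE)$ are finite. In particular, there is no exact sequence
\begin{equation*}
K^{(n)}_{n+1}(\cE'')\longrightarrow K^{(n)}_n(\cE')\longrightarrow K^{(n)}_n(\cE).
\end{equation*}
\item For the commutative ring $\Lambda=\F_p[t,x,y]/(x,y)^2$, which does not depend on $n$, the sequence $\K^{(n)}(\cE')\to\K^{(n)}(\cE)\to\K^{(n)}(\cE'')$ is not a homotopy fibration.
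\end{enumerate}
\end{theorem}
\begin{proof}
By Quillen's theorems \cite{Qui72,Qui73}, the groups $K_j(\F_p)$ are finite for $j\geq1$, and
\begin{equation*}
K_j(k)\cong K_j(\F_p),\qquad K_{j+1}(k')\cong K_{j+1}(\F_p)\oplus K_j(\F_p).
\end{equation*}

For (1), we apply Proposition~\ref{prop:cyclic} with $m=n$ to both $k$ and $k'$. By Theorem~\ref{thm:raptis}, the group $K^{(n)}_n(\cE)\cong K_n(k)^{n+1}$ is finite. The same theorem shows that $K^{(n)}_{n+1}(\cE'')$ is a quotient of $K_{n+1}(k')^{n+1}\oplus k'$. The summand $k'$ consists of symbols, which vanish in this quotient by Lemma~\ref{lem:symbol}. So $K^{(n)}_{n+1}(\cE'')$ is finite too.

On the other hand, the cokernel of $K_{n+1}(\Lambda)\to K_{n+1}(\Lambda[t\inv])$ contains the infinite group $k'/k$ as a summand. By (K1), this cokernel injects into $K_n(\cT)$. Finally, $K_n(\cT)\cong K^{(n)}_n(\cE')$ by Lemma~\ref{lem:sequence} and Theorem~\ref{thm:raptis}.

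For (2), take $m=n$ and $\xi=\sigma(Y,t\inv g)\in K_{n+1}(\Lambda[t\inv])$. By Lemma~\ref{lem:fold} we have $\varphi_\ast\xi=\sigma(X,t\inv h)$. By Proposition~\ref{prop:cyclic}, this class does not come from $K_{n+1}(N_n(k))$. So $\xi$ does not come from $K_{n+1}(\Lambda)$, and its boundary $\partial\xi\in K_n(\cT)$ is nonzero.

If the sequence in (2) were a homotopy fibration, then $\mu$ would commute with the boundary maps. We would get $\mu\partial\xi=\partial\mu\xi=0$, by Lemma~\ref{lem:symbol}. This contradicts the injectivity of $\mu$ on $K_n(\cT)$.
\end{proof}

\begin{ex}
Take $n=1$ and $p=2$ in part (1). Since $K_1(\F_2)=K_2(\F_2)=0$, we obtain an exact sequence $\D'\to\D\to\D''$ of derivators of exact categories with
\begin{equation*}
K_2(\D'')=0,\qquad K_1(\D')\text{ infinite},\qquad K_1(\D)=0 .
\end{equation*}
\end{ex}

The failure in Theorem~\ref{thm:nolocalization} occurs as early as it can. By (K1) and Theorem~\ref{thm:raptis}, the part of the long exact sequence that begins with $K^{(n)}_n(\cE')\to K^{(n)}_n(\cE)$ always exists. The failure is also necessarily $p$-primary, by Proposition~\ref{prop:awayfromp}.

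\begin{remark}
Two questions remain open. First, Theorem~\ref{thm:model} uses countability, and we do not know whether every triangulated derivator on $\Dirf$ has a model. Second, we have not characterized the exact categories that satisfy comparison. By Corollary~\ref{cor:heart}, the projective modules over a regular noetherian ring do. It would be interesting to know whether, for algebras of finite type over a field, this property characterizes regularity.
\end{remark}

\end{document}
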